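\documentclass[10pt,a4paper,leqno]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathtools,bm,esint}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Sb}{\mathbf{S}}
\newcommand{\Ub}{\mathbf{U}}
\newcommand{\sg}{\bm{\sigma}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\Dh}{|\nabla|}
\newcommand{\pt}{\partial}
\newcommand{\im}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\DeclareMathOperator{\tr}{tr}
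\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Hydrodynamic Limit of the Haldane--Shastry Chain]{Hydrodynamic Limit of the Quantum Haldane--Shastry Spin Chain and Derivation of the Half-Wave Maps Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a hydrodynamic limit, on the Euler scale and for all times, for the spin density of the quantum spin-$\frac12$ Haldane--Shastry chain. The initial states are only assumed to be locally ergodic. They may be mixed or entangled, and they need not be in local equilibrium. The limit is given by the unique weak solution of the matrix-valued kinetic equation
$$
\pt_t\mu+v\,\pt_x\mu+\{\mu,\pt_x\rho\}+\im[\mu,\Dh\rho]=0,\qquad \rho=\int_{-1}^1\mu(dv).
$$
For fully polarized data of finite energy, this equation reduces to the half-wave maps equation $\pt_t\Sb=\Sb\times\Dh\Sb$. We thus derive the latter from the quantum chain, globally in time, in the whole energy space, and without a large-spin limit. For coherent states with a Lipschitz profile we obtain the sharp error bound $(1+|t|)/\sqrt N$. For collinear data the kinetic equation reduces to free transport, as predicted by generalized hydrodynamics.
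\end{abstract}

\maketitle

\section{Introduction and Main Results}

The aim of this paper is to obtain the \textbf{half-wave maps equation}
\begin{equation}\tag{HWM}
\pt_t\Sb=\Sb\times\Dh\Sb
\end{equation}
directly from quantum mechanics, and to find the equation that replaces it when the spins are not fully polarized. In (HWM) the unknown maps $\R\times\T$ into the sphere $\Ss^2$, where $\T=\R/2\pi\Z$, and $\Dh$ is the Fourier multiplier with symbol $|k|$.

The equation was introduced in \cite{ZhSt-15,LeSc-18} as a formal limit of the Haldane--Shastry quantum spin chain \cite{Ha-88,Sh-88}. That derivation has two steps: the spins $\frac12$ are replaced by large, hence classical, spins, and then the lattice spacing is sent to zero. Lenzmann and Sok \cite{LeSo-20} made the second step rigorous. They showed that the classical chain converges along subsequences to weak solutions of (HWM), and to strong solutions for short times. The first step, however, changes the model. It leaves open how the magnetization of the Haldane--Shastry chain itself behaves on large scales, and this is the question answered here.

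\subsection{Setting of the Problem}

Let $x_j=2\pi j/N$ and $z_j=e^{\im x_j}$ for $j=1,\dots,N$, with indices read modulo $N$. We put $\HH_N=(\C^2)^{\otimes N}$. If $B$ belongs to the algebra $M_2$ of complex $2\times2$ matrices, then $B_j$ denotes its action on the $j$-th factor. With the Pauli matrices $\sg=(\sigma^1,\sigma^2,\sigma^3)$ and the matrix units $E^{ab}$, the operator exchanging the factors $j\ne k$ is
$$
P_{jk}=\tfrac12(1+\sg_j\cdot\sg_k)=\sum_{a,b}E^{ab}_jE^{ba}_k .
$$
The \textbf{Haldane--Shastry (HS) chain} has the Hamiltonian
\begin{equation}
H_N=\frac2N\sum_{j<k}h_{jk}(P_{jk}-1),\qquad h_{jk}=\frac1{|z_j-z_k|^2}=-\frac{z_jz_k}{(z_j-z_k)^2}.
\end{equation}
Observables evolve by $O(t)=e^{\im tH_N}Oe^{-\im tH_N}$, so that
\begin{equation}\label{eq:heis}
\boxed{\pt_t\sg_j=-\frac2N\sum_{k\ne j}\frac{\sg_j\times\sg_k}{|z_j-z_k|^2}}
\end{equation}
Replacing the operators $\sg_j$ by unit vectors gives the system $\pt_t\Sb_N=\Sb_N\times\Dh_N\Sb_N$ of \cite{LeSo-20}. Neighboring spins are coupled with strength of order $N$, so \eqref{eq:heis} is written on the Euler scale.

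Let $\omega_N$ be a state on $\HH_N$, pure or mixed, and set $\|O\|_{\omega_N}=\omega_N(O^*O)^{1/2}$. We write $\fint=\frac1{2\pi}\int_\T dx$. The problem is to find a field $\Sb(t,x)\in\R^3$ for which the law of large numbers
\begin{equation}\label{eq:LLN}
\lim_{N\to\infty}\ \sup_{|t|\le T}\Big\|\frac1N\sum_j\bm\varphi(x_j)\cdot\sg_j(t)-\fint\bm\varphi\cdot\Sb(t)\Big\|_{\omega_N}=0
\end{equation}
holds for all $T>0$ and $\bm\varphi\in C(\T;\C^3)$.

In general $\Sb$ does not obey a closed equation, and further densities are needed. The \textbf{quantum Lax matrix} \cite{ShSu-93,BGHP-93} is the $N\times N$ matrix $L_N$ with zero diagonal and operator entries
\begin{equation}
(L_N)_{jk}=\frac2N\,\theta_{jk}P_{jk},\qquad\theta_{jk}=\frac{z_j}{z_j-z_k}\qquad(j\ne k).
\end{equation}
For $n\ge0$ and $F\in C(\T;M_2)$ we define
\begin{equation}
\QQ_{N,n}[F]=\frac1N\sum_{j,k}(L_N^n)_{jk}\,F(x_k)_k .
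\end{equation}
For $n=0$ this is the spin density tested against $F$. For constant $F$ these operators are the conserved Yangian charges of \cite{BGHP-93}.

Let us recall what is known. In the physics literature, hydrodynamic equations for the HS chain with magnetization along a fixed axis were proposed by Kulkarni, Franchini and Abanov \cite{KuFrAb-09} and by Bulchandani \cite{Bu-24}. The latter work uses generalized hydrodynamics \cite{BCDF-16,CaDoYo-16} and predicts a non-interacting Boltzmann equation. Euler-scale limits have been proved for some classical integrable systems, namely hard rods \cite{BoDoSu-83}, the box-ball system \cite{CrSa-21} and the Toda lattice \cite{AgNi-26}. We are not aware of an earlier proof of a hydrodynamic limit for the HS chain.

As for (HWM), G\'erard and Lenzmann \cite[Theorem 2.1 and Section 3.2]{GeLe-26} showed that the smooth flow on rational data extends to a unique continuous flow $\Phi_t$ on $H^{1/2}(\T;\Ss^2)$. Its orbits are weak solutions with conserved energy. Moreover, $\Ub(t)=\Phi_t(\Sb_0)\cdot\sg$ satisfies the explicit formula
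\begin{equation}\label{eq:GL}
\wh\Ub(t,k)=\fint\big(e^{-\im tT_{\Ub(0)}}T_{\bar z}\big)^k\,\Pi_+\Ub(0)\qquad(k\ge0).
\end{equation}
Here and below $z=e^{\im x}$ and $\wh f(k)=\fint z^{-k}f$. Further, $\Pi_+$ is the projection onto the frequencies $k\ge0$, and $T_bG=\Pi_+(bG)$. We abbreviate $f^+=\Pi_+f$ and $f^-=f-f^+$. Norms in $L^2(\T;M_2)$ refer to $\fint$ and to the Hilbert--Schmidt norm $|\cdot|$. Scalar products are antilinear in the first argument.

\subsection{Hydrodynamic Limit leading to a Kinetic Equation}

Let $\mathfrak A$ be the algebra of local observables of a spin-$\frac12$ chain on $\Z$, with the shift $\tau(B_j)=B_{j+1}$. A translation-invariant state $\omega$ on $\mathfrak A$ has a GNS representation with cyclic vector $\Omega$, and $U(O\Omega)=\tau(O)\Omega$ defines a unitary operator. The state is \emph{ergodic} if $\ker(U-1)=\C\Omega$; see \cite[Section 4.3]{BrRo-87}. For $O\in\mathfrak A$ and large $N$ we regard $\tau^j(O)$ as an operator on $\HH_N$.

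\begin{definition}
A sequence of states $(\omega_N)$ is \textbf{locally ergodic} if there is a weakly measurable family $(\omega^x)_{x\in\T}$ of ergodic states, called its local states, such that
\begin{equation}\label{eq:LE}
\lim_{N\to\infty}\frac1N\sum_jf(x_j)\,\omega_N(\tau^j(O))=\fint f(x)\,\omega^x(O)
\end{equation}
for all $f\in C(\T)$ and $O\in\mathfrak A$.
\end{definition}

Examples are product states with a piecewise continuous profile, the N\'eel state, and tensor products of finitely many ergodic states restricted to macroscopic arcs. The class is stable under spin rotations that depend continuously on $x$.

To an ergodic state we attach a velocity distribution. Let $s(e^{\im\xi})=\xi/\pi-1$ for $0\le\xi<2\pi$; this is the group velocity of a magnon with momentum $\xi\neq0$. On the GNS space of $\omega$, the bounded self-adjoint operator
\begin{equation}
A_\omega=\sum_{a,b}E_0^{ab}\,s(U)\,E_0^{ba}
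\end{equation}
commutes with every $B_0$. Hence
\begin{equation}
\tr\big(B\,\mu_\omega(I)\big)=\langle\Omega,\mathbf 1_I(A_\omega)B_0\Omega\rangle\qquad(B\in M_2,\ I\subset\R\text{ Borel})
\end{equation}
defines a positive $M_2$-valued measure $\mu_\omega$. Its total mass is the one-site density matrix of $\omega$, and we will see that it is supported in $[-1,1]$.

These measures will evolve by the \textbf{kinetic equation}
\begin{equation}\tag{K}
\boxed{\pt_t\mu+v\,\pt_x\mu+\{\mu,\pt_x\rho\}+\im[\mu,\Dh\rho]=0,\qquad\rho(t,x)=\int_{-1}^1\mu(t,x,dv)}
\end{equation}
where $\{\cdot,\cdot\}$ is the anticommutator. If $\mu=\frac12(f+\mathbf m\cdot\sg)$ and $\rho=\frac12(1+\Sb\cdot\sg)$, it reads
$$
(\pt_t+v\pt_x)f+\mathbf m\cdot\pt_x\Sb=0,\qquad(\pt_t+v\pt_x)\mathbf m+f\,\pt_x\Sb=\mathbf m\times\Dh\Sb .
$$

The products in (K) are not defined for rough data, so we pass to conserved densities. By a \emph{kinetic profile} we mean a weakly measurable family $\mu(x,dv)$ of positive $M_2$-valued measures on $[-1,1]$ with mass $\rho(x)\le1$. Its moments $\mu_n\in L^\infty$ and its \emph{charge densities} $q_n\in L^2$ are defined by
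\begin{equation}\label{eq:qn}
\mu_n=\int v^n\mu(dv),\qquad q_n=\mu_n+2\sum_{m=0}^{n-1}\mu_m\,q_{n-1-m}^+\qquad(n\ge0).
\end{equation}
Thus $q_0=\rho$, and the sequence $(q_n)$ determines $\mu$.

\begin{definition}
A family $\mu(t)$ of kinetic profiles is a \textbf{weak solution} of (K) if all $\wh q_n(t,k)$ are $C^1$ in $t$ and
\begin{equation}\label{eq:weak}
\pt_tq_n^\pm+\pt_xq_{n+1}^\pm=\pm2(\pt_x\rho^\pm)\,q_n^\pm\qquad(n\ge0)
\end{equation}
holds for every Fourier coefficient.
\end{definition}

Each Fourier coefficient of the right side of \eqref{eq:weak} is a finite sum, so no regularity is needed. When the moments are smooth, \eqref{eq:weak} is equivalent to (K); see Lemma \ref{lem:K}. Our main result is the following.

\begin{theorem}\label{thm:hydro}
Let $(\omega_N)$ be locally ergodic with local states $\omega^x$. Then (K) has a unique weak solution $\mu(t)$, $t\in\R$, with $\mu(0,x)=\mu_{\omega^x}$. For all $T>0$, $n\ge0$ and $F\in C(\T;M_2)$,
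$$
\lim_{N\to\infty}\ \sup_{|t|\le T}\Big\|\QQ_{N,n}[F](t)-\fint\tr\big(F\,q_n(t)\big)\Big\|_{\omega_N}=0 .
$$
In particular, $\rho=\frac12(1+\Sb\cdot\sg)$ with $|\Sb|\le1$, and \eqref{eq:LLN} holds.
\end{theorem}

\begin{remarks*}
1) No decay of correlations, no energy bound and no regularity in $x$ is assumed. The local states need not be stationary for the HS dynamics.

2) The magnetization solves (HWM) with an additional spin current:
\begin{equation}\label{eq:first}
\pt_t\Sb+\pt_x\int_{-1}^1(1+v)\,\mathbf m(dv)=\Sb\times\Dh\Sb .
\end{equation}
For $\Sb\in L^2$, the right side is the distribution with Fourier coefficients $\frac12\sum_l(|l|-|k-l|)\,\wh\Sb(k-l)\times\wh\Sb(l)$. This is the cancellation used in \cite{LeSo-20}.

3) The theorem concerns the spin density and the Yangian charge densities, which form a closed system. It makes no statement about the energy density.
\end{remarks*}

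The next result makes the limit explicit in two cases. A measure $\mu$ is determined by the function
$$
g_\mu(\lambda)=1-2\int\frac{\mu(dv)}{\lambda-v},\qquad\lambda\in\C\setminus[-1,1].
$$

\begin{theorem}\label{thm:explicit}
$(i)$ If $\omega=\rho^{\otimes\Z}$ for a density matrix $\rho\in M_2$, then
$$
g_{\mu_\omega}(\lambda)=\exp\Big(\rho\,\log\frac{\lambda-1}{\lambda+1}\Big).
$$
In particular, $\mu_\omega=\rho\,\delta_{-1}$ if $\rho$ is a projection.

$(ii)$ In Theorem \ref{thm:hydro}, suppose that all $\omega^x$ are invariant under spin rotations about the third axis. Then there is a measurable diagonal matrix $0\le\nu_0(x,v)\le1$ such that, for all $t$ and a.\,e.~$x$,
$$
g_{\mu(t,x)}(\lambda)=\exp\Big(-\int_{-1}^1\frac{\nu_0(x-vt,v)}{\lambda-v}\,dv\Big),\qquad\rho(t,x)=\frac12\int_{-1}^1\nu_0(x-vt,v)\,dv .
$$
If in addition the $\omega^x$ are product states, then $\nu_0(x,v)=\rho(0,x)$, and hence
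\begin{equation}\label{eq:melt}
\Sb(t,x)=\frac1{2t}\int_{x-t}^{x+t}\Sb(0,y)\,dy .
\end{equation}
\end{theorem}

\begin{remarks*}
1) Part $(ii)$ proves that collinear spin transport is governed by the free equation $\pt_t\nu+v\pt_x\nu=0$, as predicted in \cite{Bu-24}. We do not evaluate $\nu_0$ for Gibbs states at finite temperature. The non-collinear equation (K) seems to be new even at a formal level.

2) By \eqref{eq:melt}, a domain wall melts into a linear profile. Such a profile was observed numerically in \cite{AnKe-26}.
\end{remarks*}

\subsection{Fully Polarized States and Half-Wave Maps}

We define the mean magnetization by $\Sb_N(t,x)=\omega_N(\sg_j(t))$ for $x\in[x_j,x_{j+1})$. The space VMO of functions of vanishing mean oscillation contains both $H^{1/2}(\T)$ and $C(\T)$.

\begin{theorem}\label{thm:HWM}
Let $\Sb_0\in\mathrm{VMO}(\T;\Ss^2)$, and let $\omega_N$ be arbitrary states such that $\Sb_N(0)\rightharpoonup\Sb_0$ weakly in $L^2$. Then there is a distributional solution $\Sb\in C(\R;L^2(\T;\Ss^2))$ of (HWM) with $\Sb(0)=\Sb_0$ such that \eqref{eq:LLN} holds and
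$$
\lim_{N\to\infty}\ \sup_{|t|\le T}\|\Sb_N(t)-\Sb(t)\|_{L^2}=0\qquad\text{for all $T>0$.}
$$
If $\Sb_0\in H^{1/2}(\T;\Ss^2)$, then $\Sb(t)=\Phi_t(\Sb_0)$.
\end{theorem}

\begin{remarks*}
1) The corresponding solution of (K) is $\mu=\frac12(1+\Sb\cdot\sg)\,\delta_{-1}$.

2) The assumption $\Sb_0\in\mathrm{VMO}$ cannot be dropped. The domain wall $\Sb_0=(0,0,\operatorname{sgn}\sin x)$ is stationary for (HWM) and for the classical chain, whereas the quantum chain follows \eqref{eq:melt}.
\end{remarks*}

For coherent states we can say for how long (HWM) remains accurate.

\begin{theorem}\label{thm:rate}
Let $\Sb_0:\T\to\Ss^2$ be Lipschitz and let $\omega_N=\bigotimes_j\frac12(1+\Sb_0(x_j)\cdot\sg)$. Then
$$
\Big\|\frac1N\sum_j\bm\varphi(x_j)\cdot\sg_j(t)-\fint\bm\varphi\cdot\Phi_t(\Sb_0)\Big\|_{\omega_N}\le C\,\frac{1+|t|}{\sqrt N}\,\|\bm\varphi\|_{H^2}
$$
for all $t\in\R$, $N\ge2$ and $\bm\varphi\in H^2(\T;\C^3)$, where $C$ depends only on $\|\pt_x\Sb_0\|_{L^\infty}$.

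For the stationary solution $\Sb_0=(\cos x,\sin x,0)$ and $\bm\varphi=e^{-\im x}(1,\im,0)$, the square of the left side equals $\frac1N+2\big(1-\cos^{N-1}(t/N)\big)$.
\end{theorem}

Thus the bound is sharp up to a constant for $|t|\le\sqrt N$. The approximation is valid for $t=o(\sqrt N)$, and in general it fails at times of order $\sqrt N$.

\subsection{Comments on the Proofs}

The compactness method of \cite{LeSo-20} needs a closed equation on the lattice, and the expectation of \eqref{eq:heis} is not closed. The usual way to close it would be to prove local equilibrium at positive times. We avoid this by three steps.

First, we solve the Heisenberg equations for the densities exactly (Proposition \ref{prop:EF}). The formula is a quantum counterpart of the explicit formulae in \cite{Ge-23,GeLe-26}, and it rests on the known Lax relation \cite{ShSu-93,BGHP-93}. For rational Calogero models, exact operator solutions and transport equations are found in \cite{OdSa-07,BuEs-26}. Since $\|L_N\|\le1$, the formula reduces the dynamics to a static problem about polynomials in $L_N$ and a diagonal unitary matrix.

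Second, we solve the static problem. Up to one-site operators, $L_N$ is a function of the lattice shift with a single jump, located at momentum zero. Ergodicity implies that only the macroscopic profile sees this jump. Hence $L_N$ converges strongly to the sum of the local operator $A_{\omega^x}$ and a Szeg\H{o} projection. We use convergence on varying Hilbert spaces as in \cite{KuSh-03}.

Third, the limiting operators have a commutator of finite rank which is preserved in time. We recover $\mu(t)$ from it by the symbol construction from the theory of hyponormal operators; see \cite{MaPu-89}. For VMO data, compactness of Hankel operators then shows that $\Sb(t)$ stays on the sphere. This plays the role of the stability principle in \cite{GeLe-26}. The results of \cite{GeLe-26} are used only to identify our limit with $\Phi_t$.

\section{Preliminaries}

\subsection{An Exact Formula for the Quantum Dynamics}

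Let $\wt\HH_N$ be the space of tuples $u=(u_j)_{j=1}^N$ of vectors in $\HH_N$, with $\|u\|^2=\frac1N\sum_j\|u_j\|^2$. One may think of $j$ as the position of a tagged spin. The isometry $V_N:\HH_N\to\wt\HH_N$ is given by $(V_N\psi)_j=\psi$, so that $V_N^*u=\frac1N\sum_ju_j$. For $B\in M_2$ and a transposition $\pi$ we put
$$
(Z_Nu)_j=z_ju_j,\quad(U_Nu)_j=u_{j+1},\quad(\wt Bu)_j=B_ju_j,\quad(\wt P_\pi u)_j=P_\pi u_{\pi(j)},
$$
and $e_j$ denotes the projection onto the $j$-th component. The $\wt P_\pi$ generate a unitary representation of the symmetric group. They commute with $\wt B$ and satisfy $\wt P_\pi e_j=e_{\pi(j)}\wt P_\pi$ and $\wt P_\pi V_N=V_NP_\pi$. In this notation,
$$
L_N=\frac2N\sum_{j\ne k}\theta_{jk}\,e_j\wt P_{jk},\qquad\QQ_{N,n}[z^{-k}B]=V_N^*L_N^nZ_N^{-k}\wt BV_N .
$$
We also set $\wt H_N=\frac2N\sum_{j<k}h_{jk}(\wt P_{jk}-1)$. The commutation in the next lemma is the quantum Lax relation of \cite{ShSu-93,BGHP-93}.

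\begin{lemma}\label{lem:lax}
We have $L_N=\wt H_N-Z_N\wt H_NZ_N^{-1}$ and $[\wt H_N,L_N]=0$. In particular, $L_N$ is self-adjoint.
\end{lemma}

\begin{lemma}\label{lem:trace}
The eigenvalues of $L_N$ are $v_j=1-\frac{2j-1}N$, $j=1,\dots,N$. In particular, $\|L_N\|\le1$. If $\omega_N=\rho^{\otimes N}$ and $|\lambda|>1$, then
$$
\tr B+2\,\omega_N\big(V_N^*(\lambda-L_N)^{-1}\wt BV_N\big)=\tr\Big(B\prod_{j=1}^N\Big(1+\frac{2\rho}{N(\lambda-v_j)}\Big)\Big).
$$
\end{lemma}

Both lemmas are proved in Appendix \ref{sec:aux}.

\begin{proposition}\label{prop:EF}
For all $t\in\R$, $n\ge0$, $k\in\Z$ and $B\in M_2$,
\begin{equation}\label{eq:EF}
\boxed{\QQ_{N,n}[z^{-k}B](t)=V_N^*\,L_N^n\,\big(e^{\im tL_N}Z_N\big)^{-k}\,\wt B\,V_N}
\end{equation}
\end{proposition}

\begin{proof}
Lemma \ref{lem:lax} gives $Z_Ne^{-\im t\wt H_N}Z_N^{-1}=e^{-\im t\wt H_N}e^{\im tL_N}$, that is,
$$
e^{\im t\wt H_N}Z_Ne^{-\im t\wt H_N}=e^{\im tL_N}Z_N .
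$$
It remains to note that $\wt H_NV_N=V_NH_N$ and that $\wt H_N$ commutes with $L_N$ and $\wt B$.
\end{proof}

We will need a second expression for $L_N$. The sum $\sum_{r=1}^{N-1}z_r^m/(1-z_r)$ equals $(N-1)/2$ for $m=N$, as one sees by pairing $r$ with $N-r$. For $1\le m<N$ it increases by $1$ when $m$ is replaced by $m+1$. Hence it equals $m-(N+1)/2$ for $1\le m\le N$. Since $U_N^N=1$ and $V_NV_N^*$ projects onto $\ker(U_N-1)$, we obtain
\begin{equation}\label{eq:conv}
L_N=\sum_{a,b}\wt E^{ab}\,\sC_N\,\wt E^{ba},\qquad\sC_N=\frac2N\sum_{r=1}^{N-1}\frac{U_N^r}{1-z_r}=s(U_N)+2V_NV_N^*-\frac1N .
\end{equation}

\subsection{Weak Solutions of the Kinetic Equation}

For a kinetic profile, consider the formal power series in $\lambda^{-1}$
$$
g=1-2\sum_{n\ge0}\mu_n\lambda^{-n-1},\qquad g_\pm=1\pm2\sum_{n\ge0}q_n^\pm\lambda^{-n-1}.
$$
The recursion \eqref{eq:qn} says that $g_+-g_-=(1-g)g_+$. It is therefore equivalent to the Wiener--Hopf factorization
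\begin{equation}\label{eq:WH}
g\,g_+=g_- .
\end{equation}
Likewise, \eqref{eq:weak} is equivalent to the vanishing of
\begin{equation}\label{eq:Rpm}
R_\pm=(\pt_t+\lambda\pt_x)g_\pm\mp2(\pt_x\rho^\pm)g_\pm .
\end{equation}

\begin{lemma}\label{lem:K}
Let $\mu(t)$ be a family of kinetic profiles on a time interval containing $0$.
\begin{enumerate}
\item[$(i)$] If all moments are smooth in $(t,x)$, then $\mu$ is a weak solution if and only if it satisfies (K) in the sense of distributions.
\item[$(ii)$] A weak solution is determined by $\mu(0)$.
\item[$(iii)$] Every weak solution with $\tr\rho=1$ satisfies \eqref{eq:first}.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ Since $v$ ranges over a compact interval, it suffices to test (K) against powers of $v$. As $2\pt_x\rho^\pm=\pt_x\rho\pm\im\Dh\rho$, equation (K) is then equivalent to the vanishing of
$$
R=(\pt_t+\lambda\pt_x)g+2(\pt_x\rho^-)g+2g\,\pt_x\rho^+ .
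$$
Differentiating \eqref{eq:WH} gives $R_-=Rg_++gR_+$. Hence $R_\pm=0$ implies $R=0$. Conversely, $R=0$ implies $g_-^{-1}R_-=g_+^{-1}R_+$. The left side has only negative frequencies and the right side only nonnegative ones, so both vanish.

$(ii)$ From $-1\le\mu_n\le1$ and \eqref{eq:qn} we get $\|q_n\|_{L^2}\le\sqrt2\,3^n$ by induction. The means $\wh q_n(t,0)$ are constant. Take two solutions with the same data. Let $k\ge1$, and suppose that their charge densities agree at the frequencies $0,\dots,k-1$. The differences $d_n(t)$ of their $k$-th coefficients satisfy
$$
\dot d_n=-\im k\,d_{n+1}+2\im k\,d_0\,\wh q_n(0,0),\qquad d_n(0)=0 .
$$
The bounded function $\delta(t)=\sup_n3^{-n}|d_n(t)|$ thus obeys $\delta(t)\le6k\,|\int_0^t\delta|$, and so it vanishes. Negative $k$ are treated in the same way, the last term being absent. Hence the $q_n$ agree, and so do the measures.

$(iii)$ We have $q_1=\mu_1+\rho^2+\rho(\rho^+-\rho^-)$. For trigonometric polynomials, the product rule gives
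$$
2(\pt_x\rho^+)\rho^+-2(\pt_x\rho^-)\rho^--\pt_x\big(\rho(\rho^+-\rho^-)\big)=[\pt_x(\rho^+-\rho^-),\rho]=-\im[\rho,\Dh\rho].
$$
Each Fourier coefficient of either side extends continuously to $\rho\in L^2$. Adding the two equations \eqref{eq:weak} with $n=0$ therefore yields $\pt_t\rho+\pt_x(\mu_1+\rho^2)=-\im[\rho,\Dh\rho]$. The traceless part of this identity is \eqref{eq:first}.
\end{proof}

\section{Hydrodynamic Limit: Proof of Theorem \ref{thm:hydro}}

Throughout this section, $(\omega_N)$ is locally ergodic with local states $\omega^x$.

\subsection{The Limit of the Lax Matrix}

Choose unit vectors $\Omega_N\in\HH_N\otimes\HH_N$ with $\omega_N(O)=\langle\Omega_N,(O\otimes1)\Omega_N\rangle$, and put $\hh_N=\wt\HH_N\otimes\HH_N$. All operators act trivially on the auxiliary factor, which we suppress. Then $\|O\|_{\omega_N}=\|O\Omega_N\|$.

Let $\mathfrak K_x$ be the GNS space of $\omega^x$, with cyclic vector $\Omega_x$. We form the direct integral
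$$
\hh=\int_\T^\oplus\mathfrak K_x\,\frac{dx}{2\pi},\qquad\Omega=(\Omega_x)_{x\in\T},
$$
whose measurable structure is generated by the sections $x\mapsto O\Omega_x$; see \cite[Section 4.4]{BrRo-87}. On $\hh$ we have the multiplication $Z$ by $z$, as well as the fiberwise operators $B_0$, $U$ and $A=\int^\oplus A_{\omega^x}$.

Let $\mathcal C$ be the space of trigonometric polynomials with coefficients in $\mathfrak A$. The vectors $X\Omega=(X(x)\Omega_x)_x$ with $X\in\mathcal C$ are dense in $\hh$. For large $N$ we define $J_NX\in\hh_N$ by
$$
(J_NX)_j=\tau^j\big(X(x_j)\big)\Omega_N .
$$
Applying \eqref{eq:LE} to $X^*X$ gives $\|J_NX\|\to\|X\Omega\|$.

For $u_N\in\hh_N$ and $u\in\hh$ we write $u_N\leadsto u$ if for every $\eps>0$ there is $X\in\mathcal C$ with
$$
\|u-X\Omega\|<\eps\qquad\text{and}\qquad\limsup_{N\to\infty}\|u_N-J_NX\|<\eps .
$$
This convergence is linear, and it implies $\|u_N\|\to\|u\|$. For uniformly bounded operators $K_N$ on $\hh_N$ and a bounded operator $K$ on $\hh$, we write $K_N\leadsto K$ if $u_N\leadsto u$ always implies $K_Nu_N\leadsto Ku$. The triangle inequality yields the following facts.
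\begin{enumerate}
\item[(a)] To prove $K_N\leadsto K$, it suffices to find, for each $u$ in a total subset of $\hh$, one sequence $u_N\leadsto u$ with $K_Nu_N\leadsto Ku$.
\item[(b)] The relation is preserved by sums, by products, and by operator-norm approximation that is uniform in $N$. It implies $\|K\|\le\sup_N\|K_N\|$.
\end{enumerate}
Testing on $J_NX\leadsto X\Omega$, we find
$$
Z_N^{\pm1}\leadsto Z^{\pm1},\qquad U_N^{\pm1}\leadsto U^{\pm1},\qquad\wt B\leadsto B_0 .
$$

Let $\mathsf p_k$ be the orthogonal projection onto the unit vector $Z^k\Omega$. The next lemma is the only place where ergodicity is used.

\begin{lemma}\label{lem:jump}
Let $\chi$ be a bounded function on the unit circle, continuous away from $1$, such that $\chi_k=\lim_{N\to\infty}\chi(e^{2\pi\im k/N})$ exists for each $k\in\Z$. Then
$$
\chi(U_N)\leadsto\chi(U)+\sum_{k\in\Z}\big(\chi_k-\chi(1)\big)\mathsf p_k .
$$
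\end{lemma}

\begin{proof}
By ergodicity, $\ker(U-1)=L^2(\T)\Omega$, and this space has the orthonormal basis $(Z^k\Omega)_{k\in\Z}$. Its orthogonal complement is the closure of the range of $U-1$. By (a), it is enough to consider the vectors $Z^k\Omega$ and $(U-1)X\Omega$ with $X\in\mathcal C$.

For $Z^k\Omega$ we take $J_N(z^k)$. This is an eigenvector of $U_N$ with eigenvalue $e^{2\pi\im k/N}$, so $\chi(U_N)J_N(z^k)\leadsto\chi_kZ^k\Omega$.

For $(U-1)X\Omega$ we take $(U_N-1)J_NX$. The function $\chi(\zeta)(\zeta-1)$ is continuous on the whole circle, hence a uniform limit of Laurent polynomials. By (b) we get $\chi(U_N)(U_N-1)\leadsto\chi(U)(U-1)$. Since $\mathsf p_k(U-1)=0$, this is the required limit.
\end{proof}

\begin{proposition}\label{prop:limit}
Let $Q=\sum_{a,b}E_0^{ab}\,\mathsf p_0\,E_0^{ba}\ge0$.
\begin{enumerate}
\item[$(i)$] We have $L_N\leadsto L$, where
\begin{equation}\label{eq:L}
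L=A+2\sum_{l\ge0}Z^{-l}QZ^l .
\end{equation}
Both $L$ and $A$ are self-adjoint contractions, and $L-Z^{-1}LZ=2Q$.
\item[$(ii)$] If $K_N\leadsto K$, then $\big\|V_N^*K_NV_N\Omega_N-\langle\Omega,K\Omega\rangle\Omega_N\big\|\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma \ref{lem:jump} with $\chi=\mathbf 1_{\{1\}}$ and with $\chi=s$ gives
$$
V_NV_N^*\leadsto\mathsf p_0,\qquad s(U_N)\leadsto s(U)+2\sum_{k<0}\mathsf p_k .
$$
Since $\mathsf p_k=Z^k\mathsf p_0Z^{-k}$, formula \eqref{eq:conv} yields $L_N\leadsto L$, and the series \eqref{eq:L} converges strongly. Lemma \ref{lem:trace} and (b) give $\|L\|\le1$. As $A$ commutes with $Z$, we have $L-Z^{-1}LZ=2Q$, and $Z^{-p}LZ^p\to A$ strongly as $p\to+\infty$. Thus $\|A\|\le1$.

For $(ii)$, note that $V_N\Omega_N=J_N1\leadsto\Omega$. Therefore
$$
V_N\big(V_N^*K_NV_N-\langle\Omega,K\Omega\rangle\big)\Omega_N\leadsto\mathsf p_0K\Omega-\langle\Omega,K\Omega\rangle\Omega=0,
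$$
and $V_N$ is an isometry.
\end{proof}

The restrictions of a single ergodic state $\omega$ to the sites $1,\dots,N$ form a locally ergodic sequence with $\omega^x=\omega$. Hence $\|A_\omega\|\le1$, and $\mu_\omega$ is supported in $[-1,1]$ as claimed above.

\subsection{Proof of Theorem \ref{thm:hydro}}

Uniqueness is Lemma \ref{lem:K}$(ii)$. We obtain the solution from the limiting operators in three steps.

\medskip
{\bf Step 1: The limit of the densities.} If a bounded operator $K$ on $\hh$ commutes with all $B_0$, we define $\E[K]\in M_2$ by
$$
\tr(B\,\E[K])=\langle\Omega,KB_0\Omega\rangle\qquad(B\in M_2).
$$
This applies to the von Neumann algebra generated by $L$ and $Z$, which contains $Q$ and $A$. The map $\E$ is positive and weakly continuous. Moreover,
\begin{equation}\label{eq:mult}
\E[KQK']=\E[K']\,\E[K].
\end{equation}
Indeed, the definition of $Q$ gives
$$
\langle\Omega,KQK'B_0\Omega\rangle=\sum_{a,b}\tr\big(E^{ab}\,\E[K]\big)\tr\big(E^{ba}B\,\E[K']\big)=\tr\big(B\,\E[K']\,\E[K]\big).
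$$

Put $Z_t=e^{\im tL}Z$. By (b) we have $e^{\pm\im tL_N}\leadsto e^{\pm\im tL}$. Propositions \ref{prop:EF} and \ref{prop:limit} now show that
\begin{equation}\label{eq:modes}
\big\|\QQ_{N,n}[z^{-k}B](t)-\tr\big(B\,\E[L^nZ_t^{-k}]\big)\big\|_{\omega_N}\to0 .
\end{equation}
Both terms are Lipschitz in $t$ with constant $|k|\,|B|$, so the convergence is locally uniform in $t$. For $n=0$ and $B=1$ the observable is the number $\frac1N\sum_jz_j^{-k}$. Hence
\begin{equation}\label{eq:marginal}
\tr\E[Z_t^{-k}]=\delta_{k0}.
\end{equation}

\medskip
{\bf Step 2: The profile at time $t$.} Since $Z_t^{-1}LZ_t=Z^{-1}LZ$, we have $L-Z_t^{-1}LZ_t=2Q$ for all $t$. With $Q_l=Z_t^{-l}QZ_t^l\ge0$, iteration gives
\begin{equation}\label{eq:tele}
Z_t^{-p}LZ_t^p=L-2\sum_{l=0}^{p-1}Q_l,\qquad Z_t^pLZ_t^{-p}=L+2\sum_{l=-p}^{-1}Q_l\qquad(p\ge0).
\end{equation}
Both sequences are monotone and bounded. They converge strongly to self-adjoint contractions
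\begin{equation}\label{eq:At}
A_t=L-2\sum_{l\ge0}Q_l,\qquad A_t'=L+2\sum_{l<0}Q_l,
\end{equation}
which commute with $Z_t$. At $t=0$ we have $A_t=A$.

Apply $\E$ to the joint spectral measure of $(Z_t,A_t)$. The result is a positive $M_2$-valued measure on $\T\times[-1,1]$. By \eqref{eq:marginal}, the first marginal of its trace is $dx/2\pi$. Disintegration therefore gives a kinetic profile $\mu(t)$ with
$$
\tr\rho(t,x)=1,\qquad\wh\mu_n(t,k)=\E[A_t^nZ_t^{-k}],\qquad\mu(0,x)=\mu_{\omega^x}.
$$

We claim that its charge densities satisfy
\begin{equation}\label{eq:qhat}
\wh q_n(t,k)=\E[L^nZ_t^{-k}].
\end{equation}
Insert \eqref{eq:At} into $L^n=A_t^n+\sum_{m=0}^{n-1}L^{n-1-m}(L-A_t)A_t^m$ and use \eqref{eq:mult}. This gives
$$
\E[L^nZ_t^{-k}]=\wh\mu_n(t,k)+2\sum_{m=0}^{n-1}\sum_{l\ge0}\wh\mu_m(t,k-l)\,\E[L^{n-1-m}Z_t^{-l}].
$$
This is \eqref{eq:qn} in Fourier variables, so \eqref{eq:qhat} follows by induction on $n$.

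By \eqref{eq:modes} and \eqref{eq:qhat}, the convergence stated in the theorem holds for trigonometric polynomials $F$. It extends to continuous $F$, because $\|\QQ_{N,n}[F]\|\le\sup|F|$ and $\|q_n(t)\|_{L^2}\le\sqrt2\,3^n$.

\medskip
{\bf Step 3: The equation.} We have $\pt_tZ_t=\im LZ_t$. For $k\ge0$, the first identity in \eqref{eq:tele} gives
$$
\pt_tZ_t^{-k}=-\im\sum_{p=1}^k\big(Z_t^{-p}LZ_t^p\big)Z_t^{-k}=-\im\Big(kL-2\sum_{0\le l<k}(k-l)Q_l\Big)Z_t^{-k}.
$$
For $k<0$, the second one gives
$$
\pt_tZ_t^{-k}=\im\sum_{p=0}^{|k|-1}\big(Z_t^pLZ_t^{-p}\big)Z_t^{-k}=-\im\Big(kL+2\sum_{k<l<0}(k-l)Q_l\Big)Z_t^{-k}.
$$
By \eqref{eq:mult} and \eqref{eq:qhat} we have $\E[L^nQ_lZ_t^{-k}]=\wh\rho(t,k-l)\,\wh q_n(t,l)$. Consequently,
$$
\pt_t\wh q_n(k)+\im k\,\wh q_{n+1}(k)=
\begin{dcases*}
2\sum_{0\le l<k}\im(k-l)\,\wh\rho(k-l)\,\wh q_n(l) & if $k\ge0$,\\
-2\sum_{k<l<0}\im(k-l)\,\wh\rho(k-l)\,\wh q_n(l) & if $k<0$.
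\end{dcases*}
$$
This is \eqref{eq:weak}, and Theorem \ref{thm:hydro} is proved. \hfill$\qed$

\section{Product States and Collinear States: Proof of Theorem \ref{thm:explicit}}

\subsection{Product States}

Let $\omega$ be any ergodic state, and let $\omega_N$ be its restriction to the sites $1,\dots,N$. At time zero the $\mu_n$ and $q_n$ do not depend on $x$. Hence $g_-=1$ and $q_n=\E[L^n]$. For $|\lambda|>1$ the series in \eqref{eq:WH} converge, and we get
\begin{equation}\label{eq:hom}
g_{\mu_\omega}(\lambda)^{-1}=1+2\,\E[(\lambda-L)^{-1}].
\end{equation}
Now let $\omega=\rho^{\otimes\Z}$. Since $(\lambda-L_N)^{-1}\leadsto(\lambda-L)^{-1}$, Proposition \ref{prop:limit}$(ii)$ and Lemma \ref{lem:trace} show that the right side of \eqref{eq:hom} equals
$$
\lim_{N\to\infty}\prod_{j=1}^N\Big(1+\frac{2\rho}{N(\lambda-v_j)}\Big)=\exp\Big(\rho\int_{-1}^1\frac{dv}{\lambda-v}\Big).
$$
This proves the formula in $(i)$. If $\rho^2=\rho$, it becomes $g_{\mu_\omega}=1-2\rho/(\lambda+1)$, which means that $\mu_\omega=\rho\,\delta_{-1}$.

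\subsection{Collinear States}

{\bf Step 1.} The rotations about the third axis act on $\mathfrak K_x$ by unitaries that fix $\Omega_x$ and commute with $U$. They commute with $A_{\omega^x}$ as well, because $\sum_{a,b}E^{ab}\otimes E^{ba}$ is rotation invariant. Hence $\mu_{\omega^x}$ is diagonal.

Each diagonal entry $\gamma(\lambda)$ of $g_{\mu_{\omega^x}}$ has nonnegative imaginary part in the upper half-plane and tends to $1$ at infinity. It is positive for $\lambda<-1$ by definition, and for $\lambda>1$ by \eqref{eq:hom}. The Herglotz representation of $\log\gamma$ (see \cite{ArDo-56}) gives
$$
\log\gamma(\lambda)=-\frac1\pi\int_{-1}^1\frac{\arg\gamma(v+\im0)}{\lambda-v}\,dv,\qquad0\le\arg\gamma\le\pi .
$$
The functions $\frac1\pi\arg\gamma(v+\im0)$ are jointly measurable in $(x,v)$. We take them as the diagonal entries of $\nu_0(x,v)$. For product states, $(i)$ shows that $\nu_0(x,v)=\rho(0,x)$.

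\medskip
{\bf Step 2.} Put
$$
\eta(t,x,\lambda)=\int_{-1}^1\frac{\nu_0(x-vt,v)}{\lambda-v}\,dv .
$$
In the upper half-plane, the diagonal entries of $e^{-\eta}$ have argument in $[0,\pi)$. They are holomorphic off $[-1,1]$, real on the rest of the real axis, and equal to $1$ at infinity. By the Herglotz representation, $e^{-\eta}=g_{\mu(t,x)}$ for a positive diagonal measure $\mu(t,x)$ on $[-1,1]$. Its mass is $\rho=\frac12\int\nu_0(x-vt,v)\,dv\le1$, and $\mu(0,x)=\mu_{\omega^x}$. By uniqueness, it remains to show that this $\mu$ is a weak solution.

Expand $\eta$ in powers of $\lambda^{-1}$. The coefficients of $\eta^\pm$ belong to every $L^p$ with $p<\infty$, and they commute. The series $e^{\eta^+}-1$ has only nonnegative frequencies, and $e^{-\eta^-}-1$ has only negative ones. Since $e^{-\eta}e^{\eta^+}=e^{-\eta^-}$ and \eqref{eq:WH} determines the $q_n$, we have $g_\pm=e^{\pm\eta^\pm}$. Furthermore,
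$$
(\pt_t+\lambda\pt_x)\eta=\pt_x\int_{-1}^1\nu_0(x-vt,v)\,dv=2\pt_x\rho .
$$
The Fourier coefficients of $\eta$ are smooth in $t$. We may therefore apply the chain rule for formal power series in $z$ or $\bar z$, and obtain $(\pt_t+\lambda\pt_x)g_\pm=\pm2(\pt_x\rho^\pm)g_\pm$. Thus \eqref{eq:Rpm} vanishes, which proves Theorem \ref{thm:explicit}. \hfill$\qed$

\section{Convergence to Half-Wave Maps: Proofs of Theorems \ref{thm:HWM} and \ref{thm:rate}}

In this section $\rho_0=\frac12(1+\Sb_0\cdot\sg)$, which is a rank-one projection for a.\,e.~$x$.

\subsection{Proof of Theorem \ref{thm:HWM}}

{\bf Step 1: Local ergodicity.} Since $|\Sb_N(0)|\le1=|\Sb_0|$, the convergence $\Sb_N(0)\to\Sb_0$ is strong in $L^2$. Fix an integer $r_0\ge0$. For $x\in[x_j,x_{j+1})$, let $\gamma_N(x)$ be the density matrix of $\omega_N$ on the sites $j-r_0,\dots,j+r_0$, and let $p(x)=\rho_0(x)^{\otimes(2r_0+1)}$. The union bound for commuting projections gives
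$$
1-\Tr(\gamma_Np)\le\frac12\sum_{|r|\le r_0}\big(1-\Sb_N(0,x+\tfrac{2\pi r}N)\cdot\Sb_0(x)\big),
$$
and the right side tends to zero in $L^1(\T)$. As $p$ has rank one, $\Tr|\gamma_N-p|\le2(1-\Tr(\gamma_Np))^{1/2}$. So \eqref{eq:LE} holds with the ergodic states $\omega^x=\rho_0(x)^{\otimes\Z}$. Theorem \ref{thm:hydro} provides $\mu$, $\Sb$ and \eqref{eq:LLN}.

\medskip
{\bf Step 2: Reduction to one site.} Let $F\in L^2(\T;M_2)$ act at the site $0$. Then $F\Omega=F\rho_0\Omega$ and $\|F\Omega\|=\|F\rho_0\|_{L^2}$. These vectors form a closed subspace $\hh_0\subset\hh$, which we identify with
$$
\hh_0=\{F\in L^2(\T;M_2):F=F\rho_0\},\qquad\Omega=\rho_0 .
$$
Theorem \ref{thm:explicit}$(i)$ gives $A=-1$ on $\hh_0$. For $F\in\hh_0$, the definition of $Q$ gives $Z^{-l}QZ^lF=z^{-l}\wh F(-l)\rho_0$. Thus $\hh_0$ reduces $L$, $Z$ and all $B_0$, and we restrict these operators to it. By \eqref{eq:L},
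\begin{equation}\label{eq:Lpure}
L=\mathcal P\sC\mathcal P\quad\text{on $\hh_0$},\qquad\text{where}\quad\mathcal PF=F\rho_0,\quad\sC=2\Pi_{\le0}-1,
\end{equation}
and $\Pi_{\le0}$ projects onto the frequencies $k\le0$.

\medskip
{\bf Step 3: The limit is a half-wave map.} Hankel operators with bounded VMO symbols are compact \cite[Chapter 1, Section 5]{Pe-03}. Hence $[\sC,\mathcal P]$ is compact, and so is the operator $1-L^2=\mathcal P\sC(1-\mathcal P)\sC\mathcal P$ on $\hh_0$.

Fix $t$, and let $\mathfrak g$ be the closed subspace of all $u\in\hh_0$ with $Z_t^pu\rightharpoonup0$ as $|p|\to\infty$. It is invariant under the operators $A_t$ and $A_t'$ from \eqref{eq:At}, since they commute with $Z_t$. It contains every $B_0\Omega$ by the Riemann--Lebesgue lemma, because the spectral measure of this vector for $Z_t$ is $\tr(B^*B\rho(t,x))\,dx/2\pi$. For $u\in\mathfrak g$, compactness gives
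$$
(1-A_t^2)u=\lim_{p\to+\infty}Z_t^{-p}(1-L^2)Z_t^pu=0,
$$
and likewise $(A_t')^2u=u$. So $\frac12(1+A_t)\le\frac12(1+A_t')$ are orthogonal projections on $\mathfrak g$. Their difference $\overline Q=\sum_{l\in\Z}Q_l$ is again a projection on $\mathfrak g$, and $A_t=-1$ on its range.

Since $\overline Q\ge Q$, the kernel of $\overline Q$ is orthogonal to all $B_0\Omega$. It follows that
$$
\overline QB_0\Omega=B_0\Omega,\qquad A_tB_0\Omega=-B_0\Omega .
$$
The second identity says that $\mu(t)=\rho(t)\,\delta_{-1}$. The first one and \eqref{eq:mult} give
$$
\wh\rho(t,k)=\E[\overline QZ_t^{-k}]=\sum_{l\in\Z}\wh\rho(t,k-l)\,\wh\rho(t,l).
$$
Thus $\rho(t)^2=\rho(t)$, that is, $|\Sb(t,x)|=1$ for a.\,e.~$x$. The current in \eqref{eq:first} vanishes, so $\Sb$ solves (HWM).

\medskip
{\bf Step 4: Strong convergence.} The map $t\mapsto\Sb(t)\in L^2$ is weakly continuous and has constant norm, so it is continuous. If $t_N\to t$, then \eqref{eq:LLN} implies $\Sb_N(t_N)\rightharpoonup\Sb(t)$. This convergence is strong because $|\Sb_N|\le1=|\Sb|$. Hence $\Sb_N\to\Sb$ in $L^2$, locally uniformly in time.

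\medskip
{\bf Step 5: Identification of the limit.} Let $k\ge1$ and $F_k=Z_t^k\rho_0\in\hh_0$. Then
$$
\tr(B\wh\rho(t,k))=\langle F_k,B\rho_0\rangle=\fint\tr(BF_k^*),
$$
and so $\wh\rho(t,k)=\fint F_k^*$. Consider the antilinear map $\Gamma F=\Pi_+(F^*)$ on $\hh_0$. By \eqref{eq:Lpure} we have $(LF)^*=2\rho_0\Pi_+(F^*)-F^*$. Therefore $\Gamma L=T_{2\rho_0-1}\Gamma$, and clearly $\Gamma Z=T_{\bar z}\Gamma$. We conclude that
$$
\wh\rho(t,k)=\fint\Gamma F_k=\fint\big(e^{-\im tT_{2\rho_0-1}}T_{\bar z}\big)^k\,\Pi_+\rho_0 .
$$
Since $T_{\bar z}1=0$ and the mean of $\rho$ is conserved, the Hermitian matrix $2\rho-1=\Sb\cdot\sg$ satisfies \eqref{eq:GL}. If $\Sb_0\in H^{1/2}$, this gives $\Sb(t)=\Phi_t(\Sb_0)$. \hfill$\qed$

\subsection{Rate of Convergence}

We turn to Theorem \ref{thm:rate}. Now $\omega_N$ is given by the vector $\Psi_N=\bigotimes_j\psi_j$, where $\psi_j$ is a unit vector in the range of $\rho_0(x_j)$. For $F\in H^1(\T;M_2)$ we put
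$$
(J_NF)_j=F(x_j)_j\Psi_N,\qquad\|F\|_N^2=\frac1N\sum_j|F(x_j)|^2 .
$$
Then $J_NF=J_N(F\rho_0)$ and $\|J_NF\|\le\|F\|_N$. The step function with the values $F(x_j)$ differs from $F$ by at most $\frac{2\pi}N\|\pt_xF\|_{L^2}$ in $L^2$. Hence
\begin{equation}\label{eq:sample}
\big|\|F\|_N-\|F\|_{L^2}\big|+\Big|\frac1N\sum_jF(x_j)-\fint F\Big|\le\frac{4\pi}N\|\pt_xF\|_{L^2}.
\end{equation}
Implicit constants below depend only on $\|\pt_x\Sb_0\|_{L^\infty}$.

\begin{lemma}\label{lem:consist}
For $F\in\hh_0\cap H^1$ we have
$$
\|L_NJ_NF-J_NLF\|+\big\|V_N^*J_NF-\langle\rho_0,F\rangle\Psi_N\big\|\lesssim\frac{\|F\|_{L^2}}{\sqrt N}+\frac{\|\pt_xF\|_{L^2}}N .
$$
\end{lemma}

\begin{proof}
For $j\ne k$, the product vector $P_{jk}F(x_k)_k\Psi_N$ has the factor $F(x_k)\psi_k$ at the site $j$ and the factor $\psi_j$ at the site $k$. Split the latter as $\langle\psi_k,\psi_j\rangle\psi_k+(1-\rho_0(x_k))\psi_j$. Since $\langle\psi_k,\psi_j\rangle F(x_k)\psi_k=F(x_k)\psi_j$, we get
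$$
P_{jk}F(x_k)_k\Psi_N=F(x_k)_j\Psi_N+r_{jk},\qquad\|r_{jk}\|\lesssim|z_j-z_k|\,|F(x_k)| .
$$
For fixed $j$ the vectors $r_{jk}$ are mutually orthogonal. Indeed, the factor of $r_{jk}$ at the site $k$ is orthogonal to $\psi_k$, while that of $r_{jk'}$ with $k'\ne k$ equals $\psi_k$. As $|\theta_{jk}|=|z_j-z_k|^{-1}$, it follows that
$$
\Big\|\frac2N\sum_{k\ne j}\theta_{jk}r_{jk}\Big\|^2\lesssim\frac1N\|F\|_N^2 .
$$

In the remaining sum, the convolution $\sC_N$ acts on the samples of $F$. By \eqref{eq:conv}, it multiplies the samples of $z^m$ by a number $c_N(m)\in[-1,1]$. If $c(m)$ is the symbol of $\sC$, then $c_N(m)-c(m)=(2m-1)/N$ for $-N<m\le N$. Hence
$$
|c_N(m)-c(m)|\le\min\Big(2,\frac{2|m|+1}N\Big)\qquad\text{for all $m\in\Z$.}
$$
By \eqref{eq:sample}, the function $G=\sum_m(c_N(m)-c(m))\wh F(m)z^m$ satisfies $\|G\|_N\lesssim N^{-1}\|F\|_{H^1}$. Since $J_N\sC F=J_NLF$, this proves the bound for the first term.

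For the second term, the vectors $(F(x_j)_j-\tr F(x_j))\Psi_N$ are mutually orthogonal and have norm at most $|F(x_j)|$. Their average thus has norm at most $N^{-1/2}\|F\|_N$. We conclude by \eqref{eq:sample} and $\langle\rho_0,F\rangle=\fint\tr F$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rate}}

{\bf Step 1: The upper bound.} The operator $\mathcal P\sC\mathcal P$ is self-adjoint on $L^2(\T;M_2)$ and bounded on $H^1$. Its commutator with $\pt_x$ is bounded on $L^2$, since $\rho_0$ is Lipschitz. Therefore
\begin{equation}\label{eq:H1}
\|\pt_xe^{\im tL}F\|_{L^2}\le\|\pt_xF\|_{L^2}+C|t|\,\|F\|_{L^2}\qquad(F\in\hh_0\cap H^1).
\end{equation}
We also have $Z_N^{\pm1}J_N=J_NZ^{\pm1}$ and Duhamel's formula
$$
e^{\im tL_N}J_NF-J_Ne^{\im tL}F=\im\int_0^te^{\im(t-t')L_N}(L_NJ_N-J_NL)\,e^{\im t'L}F\,dt' .
$$

Let $|B|\le1$, $k\in\Z$ and $\delta=(1+|k|)(1+|t|)/\sqrt N$. Apply \eqref{eq:EF} to $\Psi_N$ and note that $\wt BV_N\Psi_N=J_N(B\rho_0)$. We move $J_N$ to the left through the $|k|$ unitary factors, using Duhamel's formula each time. Every function $F$ that occurs has $\|F\|_{L^2}\le1$, and $\|\pt_xF\|_{L^2}\lesssim\delta\sqrt N$ by \eqref{eq:H1}. Lemma \ref{lem:consist} gives
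$$
\big\|\QQ_{N,0}[z^{-k}B](t)-\tr(B\wh\rho(t,k))\big\|_{\omega_N}\lesssim(1+|kt|)\,\frac{1+\delta}{\sqrt N}\le\delta+\delta^2 .
$$
The left side is at most $2$, so it is $\lesssim\delta$. Summation over $k$ proves the stated bound, because $\sum_k(1+|k|)|\wh{\bm\varphi}(k)|\lesssim\|\bm\varphi\|_{H^2}$.

\medskip
{\bf Step 2: Sharpness.} Let $\Sb_0=(\cos x,\sin x,0)$. This rational map satisfies $\Dh\Sb_0=\Sb_0$, so $\Phi_t(\Sb_0)=\Sb_0$. We may take $\psi_j=(1,z_j)/\sqrt2$. If $|I\rangle$ denotes the basis vector with down spins on the set $I$, then
$$
\Psi_N=2^{-N/2}\sum_{M=0}^N\Psi^{(M)},\qquad\Psi^{(M)}=\sum_{\#I=M}\Big(\prod_{j\in I}z_j\Big)|I\rangle .
$$
Applying $H_N$ to $\Psi^{(M)}$ multiplies the coefficient of $|I\rangle$ by
$$
\frac2N\sum_{j\in I,\,k\notin I}h_{jk}\Big(\frac{z_k}{z_j}-1\Big)=-\frac2N\sum_{j\in I,\,k\notin I}\theta_{kj}=-\frac{M(N-M)}N .
$$
Here we used $\sum_{k\ne j}\theta_{kj}=(N-1)/2$ and $\theta_{jk}+\theta_{kj}=1$. So $\Psi^{(M)}$ is an eigenvector, and the dynamics is the one-axis twisting of \cite{KiUe-93}.

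The observable in the theorem is $X=\frac2N\sum_j\bar z_jE^{12}_j$, and its classical value is $1$. Since $X\Psi^{(M+1)}=\frac2N(N-M)\Psi^{(M)}$, we get
$$
X(t)\Psi_N=2^{-N/2}\sum_{M=0}^N\frac{2(N-M)}N\,e^{\im t(N-1-2M)/N}\,\Psi^{(M)}.
$$
With $\|\Psi^{(M)}\|^2=\binom NM$ this gives $\|X(t)\|_{\omega_N}^2=1+\frac1N$ and $\omega_N(X(t))=\cos^{N-1}(t/N)$. The stated value of $\|X(t)-1\|_{\omega_N}^2$ follows. \hfill$\qed$

\appendix

\section{Proofs of the Auxiliary Results on the Lax Matrix}\label{sec:aux}

\subsection{Proof of Lemma \ref{lem:lax}}

The first identity follows from $h_{jk}(1-z_j/z_k)=\theta_{jk}$ and
$$
\wt P_{jk}-Z_N\wt P_{jk}Z_N^{-1}=\Big(\big(1-\tfrac{z_j}{z_k}\big)e_j+\big(1-\tfrac{z_k}{z_j}\big)e_k\Big)\wt P_{jk}.
$$
For the second one, write $L_N=\frac2N\sum_{j\ne k}\theta_{jk}\wt P_{jk}e_k$. Conjugation by $\wt P_\pi$ replaces $\theta_{jk}$ by $\theta_{\pi(j)\pi(k)}$. For fixed $k$ we therefore have
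$$
[\wt H_N,L_N]\,e_k=\frac4{N^2}\sum_\pi\sum_{j\ne k}h_\pi\big(\theta_{jk}-\theta_{\pi(j)\pi(k)}\big)\wt P_\pi\wt P_{jk}\,e_k ,
$$
where $\pi$ runs over all transpositions. Those disjoint from $\{j,k\}$ contribute nothing. The terms with $\pi=(jk)$ are multiples of $e_k$, and their sum is proportional to $\sum_{j\ne k}h_{jk}\frac{z_j+z_k}{z_j-z_k}$. This vanishes because the summand is odd in $j-k$.

The other terms are three-cycles. For distinct $j,k,m$, the cycle $\wt P_{jm}\wt P_{jk}=\wt P_{jk}\wt P_{mk}$ occurs exactly twice, with the coefficients
\begin{align*}
h_{jm}(\theta_{jk}-\theta_{mk})&=\frac{z_jz_kz_m}{(z_j-z_m)(z_j-z_k)(z_m-z_k)},\\
h_{jk}(\theta_{mk}-\theta_{mj})&=\frac{z_jz_kz_m}{(z_m-z_j)(z_j-z_k)(z_m-z_k)}.
\end{align*}
They cancel. \hfill$\qed$

\subsection{Proof of Lemma \ref{lem:trace}}

We move the sites infinitely far apart, a degeneration that also appears in \cite{BGHP-93}. For distinct $\zeta_1,\dots,\zeta_N\in\C$, let
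$$
L(\zeta)=\frac{N-1}N-\frac2N\sum_{j\ne k}\frac{\zeta_j}{\zeta_j-\zeta_k}\,e_j(1-\wt P_{jk}).
$$
Since $\sum_{k\ne j}\theta_{jk}=(N-1)/2$, we have $L(z_1,\dots,z_N)=L_N$. We claim that \emph{if $W$ commutes with all $\wt P_\pi$, then $\Tr(WL(\zeta)^n)$ does not depend on $\zeta$.}

This trace is a rational function, homogeneous of degree zero, with poles at most on the hyperplanes $\zeta_j=\zeta_k$. It suffices to exclude a pole at a generic point of each hyperplane, since the function is then a polynomial of degree zero. Consider $\zeta_1=\zeta_2$, and let $p_\pm=\frac12(1\pm\wt P_{12})$. The singular part of $L(\zeta)$ is a multiple of
$$
\frac{\zeta_1}{\zeta_1-\zeta_2}\,(e_1-e_2)p_-=\frac{\zeta_1}{\zeta_1-\zeta_2}\,p_+(e_1-e_2)p_- .
$$
So only the block $p_+L(\zeta)p_-$ is singular, and its pole is simple. Conjugation by $\wt P_{12}$ interchanges $\zeta_1$ and $\zeta_2$. Hence the regular block $p_-L(\zeta)p_+$ is odd under this interchange, and it vanishes at $\zeta_1=\zeta_2$. With $G=(\zeta_1-\zeta_2)p_++p_-$, the matrix $GL(\zeta)G^{-1}$ is therefore regular. As $G$ commutes with $W$, the claim follows.

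Now take $\zeta_j=r^j$ and let $r\to\infty$. Then $L(\zeta)$ tends to the block triangular matrix
$$
L_\infty=\sum_jv_je_j+\frac2N\sum_{j>k}e_j\wt P_{jk}.
$$
The choice $W=1$ shows that $L_N$ and $L_\infty$ have the same eigenvalues, namely the $v_j$.

Next we choose $W=V_N\rho^{\otimes N}V_N^*\wt B$. Since $\wt B$ commutes with $L(\zeta)$, the claim allows us to replace $L_N$ by $L_\infty$ in the formula of the lemma. Expanding the resolvent around the diagonal part gives
$$
2V_N^*\wt B(\lambda-L_\infty)^{-1}V_N=\sum_{m=1}^N\Big(\frac2N\Big)^m\sum_{j_1>\dots>j_m}\frac{B_{j_1}P_{j_1j_2}\cdots P_{j_{m-1}j_m}}{(\lambda-v_{j_1})\cdots(\lambda-v_{j_m})}.
$$
The product of transpositions is an $m$-cycle, so the numerator has expectation $\tr(B\rho^m)$ in the state $\rho^{\otimes N}$. Adding $\tr B$, we obtain the expansion of the product in the lemma. \hfill$\qed$

\begin{thebibliography}{BoDoSu-83}

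\bibitem[AgNi-26]{AgNi-26} Aggarwal, A. and Nicoletti, M., {\em Hydrodynamic limit of the Toda lattice}, Preprint arXiv:2611.23805 (2026).

\bibitem[AnKe-26]{AnKe-26} Anand, S., Kemp, J., Wei, J., White, C. D., Zaletel, M. P. and Yao, N. Y., {\em Robustness of Kardar--Parisi--Zhang-like transport in long-range interacting quantum spin chains}, Preprint arXiv:2602.15933 (2026).

\bibitem[ArDo-56]{ArDo-56} Aronszajn, N. and Donoghue, W. F., {\em On exponential representations of analytic functions in the upper half-plane with positive imaginary part}, J. Analyse Math. 5 (1956), 321--388.

\bibitem[BGHP-93]{BGHP-93} Bernard, D., Gaudin, M., Haldane, F. D. M. and Pasquier, V., {\em Yang--Baxter equation in long-range interacting systems}, J. Phys. A 26 (1993), 5219--5236.

\bibitem[BCDF-16]{BCDF-16} Bertini, B., Collura, M., De Nardis, J. and Fagotti, M., {\em Transport in out-of-equilibrium XXZ chains: exact profiles of charges and currents}, Phys. Rev. Lett. 117 (2016), 207201.

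\bibitem[BoDoSu-83]{BoDoSu-83} Boldrighini, C., Dobrushin, R. L. and Sukhov, Yu. M., {\em One-dimensional hard rod caricature of hydrodynamics}, J. Stat. Phys. 31 (1983), 577--616.

\bibitem[BrRo-87]{BrRo-87} Bratteli, O. and Robinson, D. W., {\em Operator algebras and quantum statistical mechanics 1}, second edition, Springer, New York, 1987.

\bibitem[Bu-24]{Bu-24} Bulchandani, V. B., {\em Hydrodynamics of spin transport in the Haldane--Shastry chain}, Preprint arXiv:2407.08727 (2024).

\bibitem[BuEs-26]{BuEs-26} Bulchandani, V. B. and Essler, F. H. L., {\em Microscopically exact transport equation for the quantum Calogero model}, Preprint arXiv:2609.03018 (2026).

\bibitem[CaDoYo-16]{CaDoYo-16} Castro-Alvaredo, O. A., Doyon, B. and Yoshimura, T., {\em Emergent hydrodynamics in integrable quantum systems out of equilibrium}, Phys. Rev. X 6 (2016), 041065.

\bibitem[CrSa-21]{CrSa-21} Croydon, D. A. and Sasada, M., {\em Generalized hydrodynamic limit for the box-ball system}, Comm. Math. Phys. 383 (2021), 427--463.

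\bibitem[Ge-23]{Ge-23} G\'erard, P., {\em An explicit formula for the Benjamin--Ono equation}, Tunis. J. Math. 5 (2023), 593--603.

\bibitem[GeLe-26]{GeLe-26} G\'erard, P. and Lenzmann, E., {\em The half-wave maps equation on $\T$: Global well-posedness in $H^{1/2}$ and almost periodicity}, Preprint arXiv:2602.20895 (2026).

\bibitem[Ha-88]{Ha-88} Haldane, F. D. M., {\em Exact Jastrow--Gutzwiller resonating-valence-bond ground state of the spin-$\frac12$ antiferromagnetic Heisenberg chain with $1/r^2$ exchange}, Phys. Rev. Lett. 60 (1988), 635--638.

\bibitem[KiUe-93]{KiUe-93} Kitagawa, M. and Ueda, M., {\em Squeezed spin states}, Phys. Rev. A 47 (1993), 5138--5143.

\bibitem[KuFrAb-09]{KuFrAb-09} Kulkarni, M., Franchini, F. and Abanov, A. G., {\em Nonlinear dynamics of spin and charge in spin-Calogero model}, Phys. Rev. B 80 (2009), 165105.

\bibitem[KuSh-03]{KuSh-03} Kuwae, K. and Shioya, T., {\em Convergence of spectral structures: a functional analytic theory and its applications to spectral geometry}, Comm. Anal. Geom. 11 (2003), 599--673.

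\bibitem[LeSc-18]{LeSc-18} Lenzmann, E. and Schikorra, A., {\em On energy-critical half-wave maps into $\Ss^2$}, Invent. Math. 213 (2018), 1--82.

\bibitem[LeSo-20]{LeSo-20} Lenzmann, E. and Sok, J., {\em Derivation of the half-wave maps equation from Calogero--Moser spin systems}, arXiv preprint (2020).

\bibitem[MaPu-89]{MaPu-89} Martin, M. and Putinar, M., {\em Lectures on hyponormal operators}, Birkh\"auser, Basel, 1989.

\bibitem[OdSa-07]{OdSa-07} Odake, S. and Sasaki, R., {\em Exact Heisenberg operator solutions for multi-particle quantum mechanics}, J. Math. Phys. 48 (2007), 082106.

\bibitem[Pe-03]{Pe-03} Peller, V. V., {\em Hankel operators and their applications}, Springer, New York, 2003.

\bibitem[Sh-88]{Sh-88} Shastry, B. S., {\em Exact solution of an $S=1/2$ Heisenberg antiferromagnetic chain with long-ranged interactions}, Phys. Rev. Lett. 60 (1988), 639--642.

\bibitem[ShSu-93]{ShSu-93} Shastry, B. S. and Sutherland, B., {\em Super Lax pairs and infinite symmetries in the $1/r^2$ system}, Phys. Rev. Lett. 70 (1993), 4029--4033.

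\bibitem[ZhSt-15]{ZhSt-15} Zhou, T. and Stone, M., {\em Solitons in a continuous classical Haldane--Shastry spin chain}, Phys. Lett. A 379 (2015), 2817--2825.

\end{thebibliography}

\end{document}
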